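\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\trace}{\mathrm{tr}}
\newcommand{\volume}{\mathrm{vol}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\dv}{\,dV}
\numberwithin{equation}{section}

\title{\bfseries Stable Einstein metrics from expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that expanding Ricci solitons resolve singularities of negative Einstein spaces of large dimension. The spaces are locally products of hyperbolic spaces, with flat cone singularities along a totally geodesic stratum. If the cone is smoothed by a strictly stable expander and the stratum has a wide tubular neighbourhood, the resolution carries a strictly stable Einstein metric of generic holonomy. We verify the stability hypothesis for all two-dimensional cones and for the Feldman--Ilmanen--Knopf expanders on $\mathcal O(-k)\to\CP^{m-1}$ with $k\geq m+3$. As an application, every sufficiently large dimension contains infinitely many closed simply connected manifolds on which the normalized Ricci flow has an attracting fixed point of negative scalar curvature and holonomy $\mathrm{SO}(n)$. These metrics have uniformly bounded geometry and are almost locally symmetric on most of their volume.
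\end{abstract}

\section{Introduction}
Einstein metrics with $\ric_g=-g$ are the fixed points of the normalized Ricci flow
\begin{align}\label{flow}
\dot g(t)=-2\ric_{g(t)}-2g(t).
\end{align}
In de Turck gauge, the linearization of this flow is $\dot h=-\Delta_Eh$, where $\Delta_E=\nabla^*\nabla-2\mathring R$ is the Einstein operator. We write $\Delta_E\geq\mu$ if $(\Delta_Eh,h)_{L^2}\geq\mu\|h\|^2_{L^2}$ for all compactly supported symmetric $2$-tensors. If this holds with $\mu>0$, we call $g$ strictly stable. A strictly stable metric on a closed manifold attracts all nearby solutions of \eqref{flow} modulo diffeomorphisms \cite{Ye93}. A basic problem is to find out which closed manifolds carry such attractors.

The classical negative Einstein manifolds are locally symmetric or K\"ahler, and their stability is treated in \cite{Koi78,DWW07}. Further closed examples come from Dehn fillings \cite{And06,Bam12} and from Gromov--Thurston branched covers \cite{FP20,HJ24}. Both constructions modify a real hyperbolic manifold in codimension two and give aspherical manifolds. Both rely on a warped product model which is known in closed form. Warped products over a one-dimensional base are also the setting of the stability results in \cite{Kro16}. For other ambient geometries, the model has a base of higher dimension and the Einstein equation is in general no longer an ODE.

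The usual way to remove an orbifold singularity is to glue in a small Ricci-flat ALE space. For Einstein metrics this is obstructed \cite{Biq13,MV20}, and the obstruction does not vanish for hyperbolic orbifolds with isolated singularities \cite{Ozu22,Yao26}. In this paper we use a different building block. If the singular stratum has large dimension, we replace its normal cone by an expanding Ricci soliton of definite size. No obstruction appears, the soliton need not have any symmetry, and its stability passes to the Einstein metric.

To state the result, let $\HH^m$ be hyperbolic space scaled so that $\ric=-g$. Fix $d_1,\dots,d_\ell\geq1$ with $d=\sum d_i\geq2$ and put
\begin{align*}
X=\HH^{p_1+d_1}\times\dots\times\HH^{p_\ell+d_\ell},\qquad n=\dim X,\qquad c_i=p_i+d_i-1.
\end{align*}
Let $(Y_i,g_i)\subset\HH^{p_i+d_i}$ be totally geodesic of dimension $p_i$, and let $Y=\prod Y_i$. The normal exponential map identifies $X$ with $\R^d\times Y$. With $x=(x_1,\dots,x_\ell)\in\prod\R^{d_i}$, the metric is
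\begin{align}\label{gX}
g_X=b_0+\sum_ie^{2U^0_i/p_i}g_i,\qquad U^0_i=p_i\log\cosh\big(|x_i|/\sqrt{c_i}\big).
\end{align}
Here $b_0=\sum b_{0,i}$, and $b_{0,i}$ is the metric of curvature $-1/c_i$ on $\R^{d_i}$ in normal coordinates. A \emph{quotient of $Y$} is a manifold whose components are quotients of $Y$ by freely acting discrete subgroups of $G=\prod\mathrm{Isom}(Y_i)$.

A \emph{flat cone of type $(d_1,\dots,d_\ell)$} is a Riemannian cone $(\cone,b_\cone)$ over a closed manifold, without its vertex, which is covered by isometric charts $x$ into $\R^d$ with transition maps in $\prod\mathrm O(d_i)$, such that $r=|x|$ is the radial coordinate. Then \eqref{gX} defines a metric on $\cone\times\Sigma$ for every quotient $\Sigma$ of $Y$. An \emph{$X$-space with normal cone $\cone$ and width $w$} is a compact length space $M_0$ containing a nonempty closed quotient $\Sigma$ of $Y$ such that
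\begin{itemize}
\item $M_0\setminus\Sigma$ is locally isometric to $X$,
\item the punctured $w$-neighbourhood of $\Sigma$ is isometric to $(\{r<w\}\times\Sigma,g_X)$.
\end{itemize}

An \emph{expander} is a complete manifold $(B,b)$ with a function $f$ satisfying $\ric_b+b=\nabla^2f$. We say that it \emph{resolves} $\cone$ if it is simply connected with irreducible holonomy, and if the complement of a compact set is identified with $\{r>r_0\}\subset\cone$ so that $b-b_\cone$, $f-r^2/2$ and all their derivatives are $O(e^{-r^2/3})$. We put $r=r_0$ on the compact set. The expander is \emph{strictly stable} if there is a $\mu_0>0$ such that
\begin{align}\label{solstable}
Q_f(h):=\int_B\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)e^f\dv\geq\mu_0\int_B|h|^2e^f\dv
\end{align}
for all compactly supported $h$. For $w>r_0$, the \emph{resolution} of $M_0$ is the closed manifold $M$ in which the $w$-neighbourhood of $\Sigma$ is replaced by $\{r<w\}\times\Sigma\subset B\times\Sigma$.

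\begin{thm}\label{main}
Let $\cone$ be a flat cone of type $(d_1,\dots,d_\ell)$ which is resolved by a strictly stable expander. Then there are $p_0$ and $\mu>0$ with the following property. For all $p_1,\dots,p_\ell\geq p_0$ and $\Lambda>0$ there is a $w_0$ such that, if $M_0$ is an $X$-space with normal cone $\cone$ and width $w\geq w_0$ and
\begin{align}\label{hyp}
\volume(\Sigma)\leq\Lambda,\qquad\volume(B_1(z))\geq\Lambda^{-1}\quad\text{for all }z\in M_0,
\end{align}
then the resolution $M$ carries a metric $g$ with $\ric_g=-g$ and restricted holonomy $\mathrm{SO}(n)$. It satisfies $\Delta_E\geq\mu$ on every covering space of $M$.

For fixed $X$ and $\Lambda$, these metrics have uniformly bounded geometry. For each $\epsilon>0$, the volume of the set where $g$ is not $\epsilon$-close to $g_X$ in $C^2$ stays bounded as $w\to\infty$.
\end{thm}

The hypothesis holds for two families of cones.

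\begin{thm}\label{solitons}
The following cones are resolved by strictly stable expanders:
\begin{itemize}
\item[(i)] the two-dimensional cone of any angle different from $2\pi$, with $B=\R^2$;
\item[(ii)] the cone $\CC^m/\Z_k$ for the scalar action, where $m\geq2$ and $k\geq m+3$, with $B$ the total space of $\mathcal O(-k)\to\CP^{m-1}$.
\end{itemize}
\end{thm}

Since $X$ may have higher rank, the resolution can have a much smaller fundamental group than the lattice it comes from.

\begin{thm}\label{simply}
For every sufficiently large $n$ there is a sequence of closed simply connected $n$-manifolds $(M_j,g_j)$ with $\ric_{g_j}=-g_j$ and the following properties.
\begin{itemize}
\item[(i)] They satisfy $\Delta_E\geq\mu$ for a universal constant $\mu>0$, and their holonomy is $\mathrm{SO}(n)$.
\item[(ii)] They have uniformly bounded geometry, and their volumes and total Betti numbers tend to infinity.
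\item[(iii)] For each $\epsilon>0$, the fraction of the volume on which $g_j$ is $\epsilon$-close in $C^2$ to a metric locally isometric to a fixed product of hyperbolic spaces tends to one.
\item[(iv)] Each $M_j$ also admits a metric of positive scalar curvature.
\end{itemize}
\end{thm}

By \cite{Ye93}, see also \cite[Section 4]{Kro16}, strict stability has the following consequence.

\begin{cor}
Let $g$ be one of the Einstein metrics of Theorem \ref{main} or Theorem \ref{simply}. Every solution of \eqref{flow} starting close enough to $g$ exists for all time and converges exponentially to $g$ modulo diffeomorphisms.
\end{cor}

To describe further examples, let $W_1,W_2$ be compact hyperbolic manifolds with totally geodesic boundary. Let $D_k(W_1,W_2)$ consist of $2k$ copies of $W_1\times W_2$, glued cyclically and alternately along $\partial W_1\times W_2$ and $W_1\times\partial W_2$. Thus $D_1$ is the double of the product, $D_2$ is the product of the doubles, and $D_{2k}$ is a $k$-fold branched cover of $D_2$.

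\begin{cor}\label{examples}
The following closed manifolds carry strictly stable negative Einstein metrics of restricted holonomy $\mathrm{SO}(n)$.
\begin{itemize}
\item[(i)] For $k\neq2$ and any two dimensions which are large in terms of $k$: the manifolds $D_k(W_1,W_2)$, for infinitely many pairs $W_1,W_2$ of these dimensions.
\item[(ii)] For $m\geq2$, a prime $k\geq m+3$ and any $n$ which is large in terms of $m$ and $k$: the resolutions of infinitely many closed hyperbolic $n$-orbifolds with normal cone $\CC^m/\Z_k$.
\end{itemize}
\end{cor}

\begin{rem}
The constant $p_0$ is not explicit, and the method gives nothing in low dimensions. For $\ell=1$ and $d=2$, the branched covers to which Theorem \ref{main} applies were shown to be Einstein in all dimensions $n\geq4$ in \cite{FP20,HJ24}. These two papers are the closest earlier work.
\end{rem}

The main step in the proof of Theorem \ref{main} is the construction of a complete Einstein metric on $B\times Y$ which is asymptotic to $g_X$. It is well known that the equation for Einstein warped products tends to the soliton equation as the fiber dimension grows, see \cite{Cas12} and compare \cite[Section 6]{Per02}. To reverse this limit, we need an implicit function theorem whose constants do not depend on the dimension. The key observation is that the curvature tensor of $X$ has bounded Hilbert--Schmidt norm, and that the nonlinear terms of the Einstein equation in de Turck gauge contain no traces. In this norm the soliton gives an approximate solution, no matter how $f$ is distributed among the warping functions.

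The passage to closed manifolds follows the scheme of \cite{HJ24}: the volume of the singular set stays bounded while its neighbourhood widens, so that the error is small in $L^2$. In Theorem \ref{simply}, the fundamental group is controlled by the Margulis normal subgroup theorem, as it is for Hilbert modular varieties.

The paper is organized as follows. Section \ref{warped} collects formulas for multiply warped products. The model is built in Section \ref{model}. Sections \ref{gluing} and \ref{kaehler} contain the proofs of Theorems \ref{main} and \ref{solitons}. In Section \ref{arith} we construct singular spaces and deduce Theorem \ref{simply} and Corollary \ref{examples}.

We use the conventions of \cite{Kro16}. Thus $\Delta=\nabla^*\nabla$ and $(\mathring Rh)_{ij}=R_{iklj}h^{kl}$, with $\mathring Rg=\ric$. The norm $|\cdot|$ of a tensor is always the Hilbert--Schmidt norm. Bounded geometry means a lower bound on the injectivity radius and bounds on the curvature and all its derivatives.

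\section{The Einstein operator on multiply warped products}\label{warped}
We start with three standard integral formulas. The form $Q_f$ is defined as in \eqref{solstable} on any Riemannian manifold with a function $f$, and $Q=Q_0$ is the quadratic form of $\Delta_E$.

\begin{lem}
Let the symmetric $2$-tensor $h$ and the function $u$ have compact support, and let $\eta_1^2+\eta_2^2=1$. Then
\begin{align}
Q_f(h)&\geq-\int\big\langle(\ric-\nabla^2f)\circ h+\mathring Rh,h\big\rangle e^f\dv,\label{koiso}\\
\int|du|^2e^f\dv&\geq\int(\trace\nabla^2f)\,u^2e^f\dv,\label{hardy}\\
Q(h)&=Q(\eta_1h)+Q(\eta_2h)-\int(|d\eta_1|^2+|d\eta_2|^2)|h|^2\dv.\label{ims}
\end{align}
\end{lem}
\begin{proof}
The first inequality is Koiso's argument \cite{Koi78} with a weight. We have $|\nabla h|^2\geq\nabla_ih_{jk}\nabla_jh_{ik}$. Integrating by parts twice and commuting derivatives gives
\begin{align*}
\int\nabla_ih_{jk}\nabla_jh_{ik}\,e^f\dv=\int\Big(|\mathrm{div}\,h+h(\nabla f,\cdot)|^2+\big\langle\mathring Rh-(\ric-\nabla^2f)\circ h,h\big\rangle\Big)e^f\dv.
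\end{align*}
For \eqref{hardy}, expand $\int|du+u\,df|^2e^f\dv\geq0$ and integrate the cross term by parts. Formula \eqref{ims} follows from the product rule.
\end{proof}

Let $B$ be a $d$-manifold. We call a tensor on $B\times Y$ \emph{invariant} if it is $G$-invariant. The invariant metrics are those of the form
\begin{align}\label{ansatz}
g=\beta+\sum_ie^{2U_i/p_i}g_i,
\end{align}
with a metric $\beta$ and functions $U_i$ on $B$. Put
\begin{align*}
F=\sum_iU_i,\qquad\alpha_i=p_i^{-1/2}dU_i.
\end{align*}
The volume element is $e^FdV_\beta\,dV_Y$. Each slice $B\times\{y\}$ is totally geodesic, and its normal bundle has a parallel trivialization which respects the factors $Y_i$. The warped product formulas give
\begin{align}
(\ric+g)|_{TB}&=\ric_\beta+\beta-\nabla^2F-\sum_i\alpha_i\otimes\alpha_i,\label{ricB}\\
(\ric+g)|_{TY_i}&=\Big(1-\frac{p_i-1}{c_i}e^{-2U_i/p_i}+\frac1{p_i}\big(\Delta_\beta U_i-\langle dF,dU_i\rangle\big)\Big)g|_{TY_i},\label{ricY}
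\end{align}
and the mixed components vanish. The curvature tensor is
\begin{align}\label{split}
R=R^\beta+\sum_iR^i+R'.
\end{align}
Here $R^i$ is the tensor of constant curvature $-c_i^{-1}e^{-2U_i/p_i}$ on $TY_i$. Up to symmetries, the nonzero components of $R'$ are
\begin{equation}\label{mixed}
\begin{aligned}
R'(v,e,e,v')&=-T_i(v,v'),\qquad T_i=p_i^{-1/2}\nabla\alpha_i+p_i^{-1}\alpha_i\otimes\alpha_i,\\
R'(e,e',e',e)&=-(p_ip_j)^{-1/2}\langle\alpha_i,\alpha_j\rangle,
\end{aligned}
\end{equation}
where $v,v'\in TB$, and $e\in TY_i$, $e'\in TY_j$ are distinct vectors of an adapted orthonormal frame. Counting components, we obtain
\begin{equation}\label{curvest}
\begin{gathered}
|R^i|\leq2e^{-2U_i/p_i},\qquad\langle\mathring R^ih,h\rangle\leq c_i^{-1}e^{-2U_i/p_i}|h|^2,\\
|R'|\leq C(\ell)\sum_i\big(|\nabla\alpha_i|+|\alpha_i|^2\big).
\end{gathered}
\end{equation}

An invariant tensor is determined by its restriction to one slice. We define its $C^j$ and H\"older norms by differentiating along the slice only. Its Sobolev norms are
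\begin{align*}
\|h\|_{L^2}^2=\int_B|h|^2e^FdV_\beta,\qquad\|h\|_{H^2}=\|h\|_{L^2}+\|\nabla h\|_{L^2}+\|\nabla^2h\|_{L^2},
\end{align*}
where $\nabla$ is the full covariant derivative of $g$. Up to the factor $\volume(\Sigma)^{1/2}$, these are the usual norms on $B\times\Sigma$ for a closed quotient $\Sigma$ of $Y$. We may therefore integrate by parts in all directions.

Derivatives of an invariant tensor along $Y$ are algebraic. Indeed, a unit vector $e\in TY_i$ is the value of a Killing field $K$ which generates transvections of $Y_i$ through the given point. Since $L_Kh=0$, we have
\begin{align}\label{fiberder}
\nabla_eh=A_e\cdot h,\qquad A_e=\nabla K=\pm p_i^{-1/2}\,\alpha_i\wedge e,\qquad\sum_e|A_e|^2=2\sum_i|\alpha_i|^2,
\end{align}
where $e$ runs through an adapted orthonormal frame of $TY$.

Finally, an invariant symmetric $2$-tensor can be written as $h=h_B+\sum p_i^{-1/2}\xi_i\,g|_{TY_i}$. This identifies it isometrically with the section $(h_B,\xi_1,\dots,\xi_\ell)$ of the bundle $S^2B\oplus\R^\ell$, whose rank does not depend on the $p_i$. Comparing quadratic forms, we find that on such tensors
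\begin{align}\label{reduced}
\Delta_Eh=\Delta_\beta h-\nabla_{\nabla F}h+Zh,\qquad\langle Zh,h\rangle=\sum_e|A_e\cdot h|^2-2\langle\mathring Rh,h\rangle,
\end{align}
with a symmetric endomorphism $Z$.

\section{Einstein metrics from solitons}\label{model}
In this section, $(B,b,f)$ is a strictly stable expander resolving $\cone$. We prove the following.

\begin{prop}\label{modelprop}
There are $p_0\geq4$ and $\mu_*\in(0,\frac12]$ such that for $p_1,\dots,p_\ell\geq p_0$ there is a complete invariant metric $g_*$ on $B\times Y$ with $\ric_{g_*}=-g_*$ and the following properties.
\begin{itemize}
\item[(i)] On the end of $B$, the difference $g_*-g_X$ lies in $H^2$ and tends to zero with all derivatives as $r\to\infty$.
\item[(ii)] We have $\Delta_E\geq\mu_*$ on $B\times\Sigma$ for every quotient $\Sigma$ of $Y$.
\item[(iii)] The holonomy algebra of $g_*$ is $\mathfrak{so}(n)$.
\end{itemize}
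\end{prop}

We consider an arbitrary sequence of tuples $(p_1,\dots,p_\ell)$ with $p=\min p_i\to\infty$. It suffices to prove the assertion for all but finitely many of them, with $\mu_*$ depending only on the expander. In this section, limits refer to this sequence, and constants $C$ are independent of the $p_i$.

\begin{lem}\label{approx}
There are radii $\rho\to\infty$ and complete invariant metrics $\bar g$, with data $\beta,U_i$ as in \eqref{ansatz}, such that:
\begin{itemize}
\item[(a)] On $\{r\geq\rho+1\}$ we have $\bar g=g_X$. On $\{r\leq\rho+1\}$, the quantities $\beta-b$, $F-f$, $\alpha_i$ and $U_i/p_i$ tend to zero uniformly, together with each derivative.
\item[(b)] The metrics $\beta$ have uniformly bounded geometry and $F\geq-C$. The quantities $\nabla^2F$, $\alpha_i$ and $e^{-2U_i/p_i}$ are uniformly bounded, together with each derivative. In particular $\|R_{\bar g}\|_{C^1}\leq C$.
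\item[(c)] The tensor $E=\ric_{\bar g}+\bar g$ satisfies $\|E\|_{C^1}+\|E\|_{L^2}\to0$.
\end{itemize}
\end{lem}
\begin{proof}
Fix a cutoff function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $\rho>r_0$, put $\chi_\rho=\chi(r-\rho)$ and
\begin{align*}
\beta=\chi_\rho b+(1-\chi_\rho)b_0,\qquad U_i=\chi_\rho f/\ell+(1-\chi_\rho)U_i^0.
\end{align*}
First keep $\rho$ fixed. As $p\to\infty$, we have $b_0\to b_\cone$ and $U^0_i\to|x_i|^2/2$ smoothly on compact sets. On $\{r\leq\rho+2\}$ the functions $U_i$ are therefore bounded in every $C^j$, so $\alpha_i\to0$ and $U_i/p_i\to0$. The bracket in \eqref{ricY} is $O(p_i^{-1})$, and hence this component of $E$ has norm $O(p_i^{-1/2})$, as do its derivatives along $B$. The component \eqref{ricB} converges to $\ric_{b_\rho}+b_\rho-\nabla^2f_\rho$, where
\begin{align*}
b_\rho=\chi_\rho b+(1-\chi_\rho)b_\cone,\qquad f_\rho=\chi_\rho f+(1-\chi_\rho)r^2/2.
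\end{align*}
Both $(b,f)$ and $(b_\cone,r^2/2)$ solve the soliton equation. The limit is thus supported in $\{\rho\leq r\leq\rho+1\}$, and it is $O(\rho e^{-\rho^2/3})$ in $C^1$. The weighted volume of this annulus is $O(\rho^de^{(\rho+1)^2/2})$. Hence the limit tends to zero in $C^1$ and in $L^2$ as $\rho\to\infty$. If we now let $\rho\to\infty$ slowly enough along the sequence, we get (a) and (c), and (b) on $\{r\leq\rho+2\}$.

On $\{r\geq\rho+1\}$ we have $U_i=U_i^0\geq0$ and
\begin{align*}
|\alpha_i|\leq1,\qquad\nabla^2U_i=p_i^{1/2}\nabla\alpha_i=\frac{p_i}{c_i}b_{0,i}-\alpha_i\otimes\alpha_i.
\end{align*}
The bounds on derivatives follow by induction. The metric $b_0$ is locally symmetric with bounded curvature. Since $b_0\geq b_\cone$, its unit balls lie in charts of $\cone$ when $r$ is large, which bounds the injectivity radius. The bound on $R_{\bar g}$ follows from \eqref{split}--\eqref{curvest}.
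\end{proof}

We will repeatedly use the following consequence of the Cauchy--Schwarz inequality:
\begin{equation}\label{notrace}
\parbox{0.85\textwidth}{If every contracted pair of indices in a product of tensors joins two different factors, then the norm of the contraction is at most the product of the norms.}
\end{equation}
Together with \eqref{fiberder} and Lemma \ref{approx}(b), it shows that the full derivative $\nabla$ of $\bar g$ is uniformly bounded from $C^{j+1}$ to $C^j$ on invariant tensors of fixed rank. The same holds for H\"older norms.

The next lemma will be applied to $\bar g$ and then to the exact solution.

\begin{lem}\label{gap}
There is a $\mu_*\in(0,\frac12]$, depending only on the expander, with the following property. Let $g$ be invariant metrics with $\|g-\bar g\|_{C^2}\to0$ and $\sup|\ric_g+g|\to0$. Then for large $p$, we have $\Delta_E\geq\mu_*$ on $(B\times\Sigma,g)$ for every quotient $\Sigma$ of $Y$.
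\end{lem}
\begin{proof}
In this proof, $\beta$, $F$ and $\alpha_i$ denote the data of $g$, and $\bar\alpha_i$ those of $\bar g$. By \eqref{notrace} and the formula for the change of the curvature tensor,
\begin{align}\label{curvclose}
\sup|R_g-R_{\bar g}|\leq C\|g-\bar g\|_{C^2}\to0.
\end{align}

We first control the volume element. This needs an argument, because a tensor of small norm can have a large trace. If $(h_B,\xi_1,\dots,\xi_\ell)$ represents $g-\bar g$, then
\begin{align*}
\alpha_i-\bar\alpha_i=\tfrac12(1+p_i^{-1/2}\xi_i)^{-1}d\xi_i.
\end{align*}
So on compact subsets of $B$ we have $\alpha_i\to0$, and $\beta\to b$ in $C^2$. By \eqref{ricB}, the $\beta$-Hessian of $F$ converges to $\ric_b+b=\nabla^2f$. Hence $\omega=d(F-f)$ satisfies $\nabla^\beta\omega\to0$ on compact sets.

Since $b$ has irreducible holonomy, a large compact connected domain $\Omega\subset B$ carries no nonzero parallel one-form. If $\sup_\Omega|\omega|$ did not tend to zero, a subsequence of the forms $\omega/\sup_\Omega|\omega|$ would converge to such a form. Thus $\omega\to0$. Up to a constant factor, $e^F$ converges to $e^f$ uniformly on compact sets.

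Next, the function $u=\trace\nabla^2f$ tends to $d$ at infinity and satisfies the soliton identity
\begin{align*}
\Delta u-\langle df,du\rangle+2u=2|\nabla^2f|^2.
\end{align*}
By the strong maximum principle, $\mu_1=\min\{1,\mu_0,\inf u\}$ is positive.

Fix $\sigma>r_0$ and let $h$ be a compactly supported tensor on $\{r\leq2\sigma\}\times\Sigma$, not necessarily invariant. Write $h=h_B+h'$, where $h_B$ is the component in $S^2B$. This splitting is parallel along the slices. By Kato's inequality, \eqref{curvest}, \eqref{curvclose} and Lemma \ref{approx}(a),
\begin{align*}
|\nabla h|^2-2\langle\mathring Rh,h\rangle\geq|\nabla^\beta h_B|^2-2\langle\mathring R^\beta h_B,h_B\rangle+\big|d|h'|\big|^2-o(1)|h|^2,
\end{align*}
where the derivatives on the right are taken along the slice. Integrate over a slice with respect to $e^FdV_\beta$. For the limit data $(b,f)$, the resulting form is bounded below by $\mu_1$, by \eqref{solstable} and \eqref{hardy}. It is then coercive in $H^1$, so the bound changes only by $o(1)$ when $(b,f)$ is replaced by $(\beta,F)$. Integrating over $\Sigma$, we get $Q(h)\geq\frac12\mu_1\|h\|_{L^2}^2$ for large $p$.

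Now let $h$ be supported in $\{r\geq\sigma\}\times\Sigma$. The curvature of $b$ tends to zero at infinity, and $\mathring R\leq1/p$ on $X$. By \eqref{curvest}, \eqref{curvclose} and Lemma \ref{approx}(a), we have $\mathring R\leq\frac14$ on this region if first $\sigma$ and then $p$ is large. So \eqref{koiso} without weight gives $Q(h)\geq\frac12\|h\|^2_{L^2}$.

Finally, choose $\eta_1,\eta_2$ as functions of $r$, supported in $\{r\leq2\sigma\}$ and $\{r\geq\sigma\}$ respectively, with $|d\eta_1|+|d\eta_2|\leq C/\sigma$. For $\sigma$ large, \eqref{ims} proves the lemma with $\mu_*=\mu_1/4$.
\end{proof}

For invariant tensors we use the norms
\begin{align*}
\|u\|_{(0)}=\|u\|_{C^{0,1/2}}+\|u\|_{L^2},\qquad\|h\|_{(2)}=\|h\|_{C^{2,1/2}}+\|h\|_{H^2},
\end{align*}
taken with respect to $\bar g$.

\begin{lem}\label{linear}
Let $p$ be large. For every invariant symmetric $2$-tensor $u$ with $\|u\|_{(0)}<\infty$, the equation $\Delta_Eh=u$ for $\bar g$ has a unique invariant solution in $H^1$, and $\|h\|_{(2)}\leq C\|u\|_{(0)}$.
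\end{lem}
\begin{proof}
By Lemma \ref{gap} and the curvature bound, the solution exists, is unique and satisfies
\begin{align*}
\|h\|_{L^2}+\|\nabla h\|_{L^2}+\|\Delta h\|_{L^2}\leq C\|u\|_{L^2}.
\end{align*}
Integration by parts gives
\begin{align*}
\|\nabla^2h\|_{L^2}^2=\|\Delta h\|_{L^2}^2+\tfrac12\big\|[\nabla,\nabla]h\big\|^2_{L^2}-\big([\nabla_a,\nabla_c]\nabla_ah,\nabla_ch\big)_{L^2}.
\end{align*}
One of the curvature terms involves $\ric=-\bar g+E$, whose eigenvalues are bounded. The others are covered by \eqref{notrace}. This proves the $H^2$ bound.

For the H\"older bound we use \eqref{reduced}. The endomorphism $Z$ is bounded in $C^1$, but the drift $\nabla F$ is not bounded. As is customary for expanders (compare \cite{Der16}), we remove it by following its flow. Let $\phi_t$ be the flow of $-\nabla F$ on $B$. Since $\nabla^2F$ and its derivatives are bounded, the metrics $\beta_t=\phi_t^*\beta$, $t\in[-1,0]$, are uniformly equivalent to $\beta$ and have uniformly bounded derivatives. The sections $h_t=\phi_t^*h$ of $S^2B\oplus\R^\ell$ satisfy
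\begin{align*}
\partial_th_t+\Delta_{\beta_t}h_t+Z_th_t=\phi_t^*u,
\end{align*}
where $Z_t$ is built from $Z$ and $\nabla^2F$ and is bounded in $C^1$.

This is a uniformly parabolic system of fixed size with scalar principal part. Its coefficients and its right hand side are H\"older continuous in space, uniformly in time. The interior Schauder estimate in the space variables holds under these assumptions; see \cite{Bra69} for one equation, the lower order coupling being absorbed by interpolation. Combined with the local $L^2$--$L^\infty$ estimate, it gives on concentric balls
\begin{align*}
\|h_0\|_{C^{2,1/2}(B_{1/2})}\leq C\sup_{t\in[-1,0]}\big(\|\phi_t^*u\|_{C^{0,1/2}(B_1)}+\|h_t\|_{L^2(B_1,dV_\beta)}\big).
\end{align*}
Because $F\geq-C$, the right hand side is at most $C\|u\|_{(0)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modelprop}]
For $g=\bar g+h$, let $V^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma^k_{ij})$ and $\Phi(g)=2\ric_g+2g-L_Vg$. We take derivatives, curvature and compositions with respect to $\bar g$. By \cite[Lemma 2.1]{Shi89},
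\begin{align*}
\Phi(g)=-g^{ac}\nabla_a\nabla_ch+g\circ\mathring R(g^{-1})+\mathring R(g^{-1})\circ g+2g-P,
\end{align*}
where
\begin{align*}
P_{ij}=g^{ac}g^{st}\big(\tfrac12\nabla_ih_{sa}\nabla_jh_{tc}&+\nabla_ah_{js}\nabla_th_{ic}-\nabla_ah_{js}\nabla_ch_{it}\\
&-\nabla_jh_{sa}\nabla_ch_{it}-\nabla_ih_{sa}\nabla_ch_{jt}\big).
\end{align*}
Write $g^{-1}=\bar g^{-1}-h+h_2$, so that $|h_2|\leq2|h|^2$ for $|h|\leq\frac12$. Since $\mathring R\bar g=\ric_{\bar g}$, we obtain
\begin{align}\label{expansion}
\Phi(\bar g+h)=2E+\Delta_Eh+E\circ h+h\circ E+\mathcal N(h),
\end{align}
with
\begin{align*}
\mathcal N(h)=(h-h_2)^{ac}\nabla_a\nabla_ch+2\mathring Rh_2-h\circ\mathring R(h-h_2)-\mathring R(h-h_2)\circ h-P.
\end{align*}
Every term of $\mathcal N$ is at least quadratic, and no factor is contracted with itself. By \eqref{notrace},
\begin{align}\label{quadratic}
\|\mathcal N(h)-\mathcal N(h')\|_{(0)}\leq C\big(\|h\|_{(2)}+\|h'\|_{(2)}\big)\|h-h'\|_{(2)}
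\end{align}
on a ball around zero of fixed radius. By Lemma \ref{linear} and Lemma \ref{approx}(c), the map
\begin{align*}
h\mapsto-\Delta_E^{-1}\big(2E+E\circ h+h\circ E+\mathcal N(h)\big)
\end{align*}
is for large $p$ a contraction of a ball of radius $C\|E\|_{(0)}$. Its fixed point gives an invariant metric $g_*=\bar g+h$ with $\Phi(g_*)=0$ and $\|h\|_{(2)}\to0$.

For each fixed tuple $(p_i)$, elliptic regularity shows that $h$ is smooth with bounded derivatives. Since $h\in L^2$ and $F\geq-C$, interpolation shows that $h$ and all its derivatives tend to zero as $r\to\infty$. This proves (i).

The contracted Bianchi identity, applied to $\ric_{g_*}+g_*=\frac12L_Vg_*$, gives $\Delta V=\ric(V)$ with respect to $g_*$. Therefore
\begin{align}\label{gauge}
\tfrac12\Delta|V|^2=-|V|^2-|\nabla V|^2+\tfrac12V(|V|^2).
\end{align}
The invariant function $|V|^2$ tends to zero at infinity, so it attains its maximum. There \eqref{gauge} gives $V=0$. Hence $\ric_{g_*}=-g_*$, and (ii) follows from Lemma \ref{gap}.

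It remains to determine the holonomy algebra $\mathfrak h$ of $g_*$. Let $\beta_*$ be the base metric. Parallel transport along a slice shows that $\mathfrak h$ contains the holonomy algebra of $\beta_*$, acting trivially on $TY$. By the Ambrose--Singer theorem, the holonomy algebra of $b$ is spanned by finitely many parallel translates of curvature endomorphisms. Irreducibility of a finite set of endomorphisms is an open condition. So the holonomy algebra of $\beta_*$ is irreducible for large $p$.

For $g_X$, the tensor $T_i$ in \eqref{mixed} equals $b_{0,i}/c_i$. By (i), the tensor $T_i$ of $g_*$ is therefore nonzero somewhere. Thus the space of $v\in TB$ with $v\wedge TY_i\subset\mathfrak h$ is nonzero. It is invariant under the holonomy algebra of $\beta_*$, so it is all of $TB$. As $TB\wedge TY$ generates $\mathfrak{so}(n)$, this proves (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{gluing}
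We now fix $p_1,\dots,p_\ell\geq p_0$ and $\Lambda$. Constants may depend on these data but not on $M_0$, and limits refer to $w\to\infty$. All norms are the usual ones on $M$.

\begin{proof}[Proof of Theorem \ref{main}]
Define a metric on $M$ by
\begin{align*}
g_w=\begin{cases}
g_*&\text{on }\{r\leq w-2\}\times\Sigma,\\
g_X+\chi(r-w+2)(g_*-g_X)&\text{on }\{w-2\leq r\leq w-1\}\times\Sigma,\\
g_X&\text{elsewhere.}
\end{cases}
\end{align*}
Its curvature and all derivatives of the curvature are uniformly bounded. Outside a tube of fixed radius, $g_w$ is uniformly equivalent to the metric of $M_0$. Every point of the tube is at bounded distance from that region. By \eqref{hyp} and volume comparison, all unit balls of $g_w$ therefore have volume bounded below. By \cite{CGT82}, so has the injectivity radius.

The error $E_w=\ric_{g_w}+g_w$ is supported in $\{w-2\leq r\leq w-1\}\times\Sigma$. By Proposition \ref{modelprop}(i), it tends to zero in every $C^j$, and
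\begin{align*}
\|E_w\|_{L^2(M)}^2\leq C\,\volume(\Sigma)\,\|g_*-g_X\|^2_{H^2(\{r\geq w-2\})}\to0.
\end{align*}

Next we show that $\Delta_E\geq\mu_*/2$ for $g_w$ on every covering space of $M$, provided $w$ is large. Since $B$ is simply connected, the preimage of the tube is $\{r<w\}\times\Sigma'$ for a quotient $\Sigma'$ of $Y$. For tensors supported in $\{r\leq w/2\}$, Proposition \ref{modelprop}(ii) gives the lower bound $\mu_*$. Outside $\{r\leq w/4\}$, we have $\mathring R\leq1/p_0+o(1)$, and \eqref{koiso} gives the lower bound $\frac12$. The claim follows from \eqref{ims}, with cutoff functions whose gradients are $O(1/w)$.

The spectral bound, bounded geometry and standard elliptic estimates imply that
\begin{align*}
\Delta_E^{-1}:C^{0,1/2}\cap L^2\to C^{2,1/2}\cap H^2
\end{align*}
is uniformly bounded on $(M,g_w)$. The expansion \eqref{expansion} and the estimate \eqref{quadratic} hold with $g_w$ in place of $\bar g$. For large $w$, the contraction argument thus gives a metric $g$ with $\Phi(g)=0$. By elliptic regularity, $g-g_w\to0$ in every $C^j$. Since $M$ is closed, \eqref{gauge} shows that $\ric_g=-g$.

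As $n$ is now fixed, uniform $C^2$-closeness to $g_w$ gives $\Delta_E\geq\mu:=\mu_*/4$ for $g$ on every covering space. The pullbacks of $g$ to $B\times Y$ converge to $g_*$ on compact sets. Finitely many parallel translates of curvature endomorphisms of $g_*$ span $\mathfrak{so}(n)$, so the same is true for $g$ if $w$ is large. Finally, the set where $g$ is not $\epsilon$-close to $g_X$ eventually lies in a tube whose radius depends only on $\epsilon$. Its volume is bounded by \eqref{hyp}.
\end{proof}

\section{Proof of Theorem \ref{solitons}}\label{kaehler}
The expanders we use are those of \cite{GHMS03} for $m=1$ and those of \cite{FIK03} for $m\geq2$. We write them in a common form. For $m\geq2$, let $a=k$ and $L=S^{2m-1}/\Z_k$. For $m=1$, let $L$ be the circle of length $2\pi/a$, where $a>0$ and $a\neq1$. The metric of $L$ is $\eta^2+g_{FS}$, where $\eta$ is the unit one-form along the Hopf circles and $g_{FS}$ has holomorphic sectional curvature $4$. Terms involving $g_{FS}$ are absent if $m=1$. Put
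\begin{align*}
\tau_0=a-m,\qquad\psi(\tau)=\tau_0\Big(\frac{\tau_0}{\tau}\Big)^{m-1}e^{\tau_0-\tau},\qquad\varphi=2(\tau-\psi),
\end{align*}
and define on $(\tau_0,\infty)\times L$
\begin{align}\label{calabi}
b=\varphi^{-1}d\tau^2+\varphi\,\eta^2+2\tau\,g_{FS},\qquad f=\tau.
\end{align}
We have $\varphi(\tau_0)=0$, $\varphi'(\tau_0)=2a$ and $\varphi'>0$. Hence $b$ extends to a complete K\"ahler metric on $\R^2$ or on $\mathcal O(-k)$, respectively. Both spaces are simply connected. With $r=\sqrt{2\tau}$, the cone metric is \eqref{calabi} with $\psi=0$, so $b$ has the required asymptotics.

The curvature of a metric of the form \eqref{calabi} is determined by three functions. These are the holomorphic sectional curvature $H_0$ of the radial complex line, the holomorphic sectional curvature $H_1$ of the lines orthogonal to it, and the bisectional curvature $H_{01}$ between the two:
\begin{equation}\label{holcurv}
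\begin{gathered}
H_0=-\frac{\varphi''}2=\psi'',\qquad H_1=\frac{2\tau-\varphi}{\tau^2}=\frac{2\psi}{\tau^2},\\
H_{01}=-\frac12\Big(\frac\varphi\tau\Big)'=-\frac\psi\tau\Big(1+\frac m\tau\Big).
\end{gathered}
\end{equation}
Since $\psi'=-\psi-(m-1)\psi/\tau$, the Ricci eigenvalues are
\begin{align*}
H_0+(m-1)H_{01}=-\psi',\qquad H_{01}+\frac m2H_1=-\frac\psi\tau.
\end{align*}
The corresponding eigenvalues of $\nabla^2f$ are $1-\psi'$ and $1-\psi/\tau$. So $\ric_b+b=\nabla^2f$, and
\begin{align}\label{tracef}
\trace\nabla^2f=2m+2\psi.
\end{align}
The holonomy is irreducible. For $m=1$ this holds because the metric is not flat. For $m\geq2$ we have $H_{01}\neq0$, so the mixed curvature endomorphisms generate $\mathfrak{su}(m)$.

\begin{proof}[Proof of Theorem \ref{solitons}]
It remains to prove \eqref{solstable}. Hermitian and anti-Hermitian tensors form parallel subbundles which are preserved by $\mathring R$, so we can treat them separately.

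For Hermitian $h$ we use the Weitzenb\"ock formula for the $(1,1)$-form $\sigma=h(J\cdot,\cdot)$, as is done for shrinking solitons in \cite{HM11}. Let $d^*_f$ be the adjoint of $d$ for the measure $e^fdV$. Then
\begin{align*}
dd_f^*+d_f^*d=dd^*+d^*d-L_{\nabla f}.
\end{align*}
The Hodge Laplacian on $\sigma$ corresponds to the Lichnerowicz Laplacian on $h$, and $\nabla^2f$ is Hermitian. So this nonnegative operator corresponds to
\begin{align*}
\Delta_Eh-\nabla_{\nabla f}h+(\ric-\nabla^2f)\circ h+h\circ(\ric-\nabla^2f)=\Delta_Eh-\nabla_{\nabla f}h-2h.
\end{align*}
Therefore $Q_f(h)\geq2\int|h|^2e^f\dv$.

On anti-Hermitian tensors, $\mathring R$ has the eigenvalues $-H_0$, $-2H_{01}$ and $-H_1$. They belong to the real parts of complex quadratic forms of degree two, one and zero in the radial line.

If $m=1$, only $-H_0=-\psi$ occurs, and $-\psi\leq\max\{0,1-a\}$. By \eqref{koiso},
\begin{align*}
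Q_f(h)\geq\min\{1,a\}\int_B|h|^2e^f\dv.
\end{align*}
If $m\geq2$, then $\psi$ is positive and convex, so $H_0,H_1>0$ and the largest eigenvalue is $-2H_{01}$. Kato's inequality, \eqref{hardy}, \eqref{holcurv} and \eqref{tracef} give
\begin{align*}
Q_f(h)\geq\int_B\Big(2m+2\psi-\frac{4\psi}\tau-\frac{4m\psi}{\tau^2}\Big)|h|^2e^f\dv.
\end{align*}
Since $0<\psi\leq\tau$ and $\tau\geq\tau_0=k-m\geq3$, the bracket is at least $2m/3$.
\end{proof}

Note that $\CC^m/\Z_k$ is of type $(2m_1,\dots,2m_\ell)$ whenever $\sum m_i=m$. A two-dimensional cone is of type $(1,1)$ if its angle is a multiple of $\pi$.

\section{Arithmetic examples}\label{arith}
We need group actions whose fixed sets have bounded volume and arbitrarily wide neighbourhoods.

\begin{lem}\label{lattices}
Let $k\geq5$ be prime, let $\ell,t\geq1$ and $N\geq2t+4$, and put $X=(\HH^N)^\ell$. There are torsion-free irreducible cocompact lattices $\Gamma_1\supset\Gamma_2\supset\dots$ in $\mathrm{SO}_0(N,1)^\ell$ and an element $s$ of order $k$ normalizing them, such that the fixed set $\Sigma_j$ of $s$ in $\Gamma_j\backslash X$ has the following properties for large $j$.
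\begin{itemize}
\item[(a)] It is nonempty and has codimension $2t$ in each factor.
\item[(b)] Its normal injectivity radius tends to infinity with $j$.
\item[(c)] Its normal bundle has a parallel trivialization, respecting the factors, in which $s$ acts on $\CC^{t\ell}$ as $\zeta=e^{2\pi i/k}$.
\item[(d)] The projection $\Sigma_j\to\Sigma_1$ is injective.
\end{itemize}
\end{lem}
\begin{proof}
Let $K$ be a totally real extension of degree $\ell+1$ of $\Q(\zeta+\bar\zeta)\subset\R$. Choose $\ell$ real embeddings of $K$ which fix $\zeta+\bar\zeta$. Choose $\theta\in\mathcal O_K$ negative at these embeddings and positive at all others. The quadratic form
\begin{align*}
\theta z_0^2+\sum_{i=1}^t\big(z_{2i-1}^2+(\zeta+\bar\zeta)z_{2i-1}z_{2i}+z_{2i}^2\big)+\sum_{i=2t+1}^Nz_i^2
\end{align*}
has signature $(N,1)$ at the chosen embeddings. It is positive definite at the remaining ones, of which there is at least one. By \cite{BHC62}, its isometries over $\mathcal O_K$ which lie in $\mathrm{SO}_0(N,1)^\ell$ form an irreducible cocompact lattice $\Gamma$.

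Each binary summand is $|z_{2i-1}+\zeta z_{2i}|^2$. Multiplication by $\zeta$ on these summands defines an element $s\in\Gamma$ of order $k$. The principal congruence subgroup $\Gamma(3)$ is torsion-free, and $\Gamma(3)/\Gamma(3^j)$ is a $3$-group. Put
\begin{align*}
\Gamma_j=\{\gamma\in\Gamma(3)\mid\gamma s\equiv s\gamma\bmod3^j\}.
\end{align*}
This group is normalized by $s$. The preimage of $\Sigma_j$ in $X$ is the union of the sets $\Fix(u)$, where $u$ runs through the set $S_j$ of elements of $s\Gamma_j$ which have a fixed point.

Let $u=s\gamma\in S_j$. Then $u^k\in\Gamma_j$ has a fixed point, so $1=u^k\equiv\gamma^k\bmod3^j$. As $k$ is prime to $3$, we conclude that
\begin{align}\label{cong}
u\equiv s\bmod3^j\qquad\text{for all }u\in S_j.
\end{align}
The $k$-th roots of unity remain distinct modulo a prime above $3$. Hence $u$ has the same characteristic polynomial as $s$. In each factor it therefore rotates $t$ orthogonal planes through the angle $2\pi/k$. Since $s\in S_j$, this proves (a).

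Suppose that $u\neq u'$ lie in $S_j$ and that their fixed sets have distance at most $D$. By \eqref{cong}, $u^{-1}u'$ is a nontrivial element of $\Gamma(3^j)$, and it moves some point by at most $2D$. The groups $\Gamma(3^j)$ are normal in the cocompact lattice $\Gamma$ and have trivial intersection. So for given $D$, this is impossible if $j$ is large. This proves (b). It also shows that the stabilizer of $\Fix(u)$ in $\Gamma_j$ is the centralizer of $u$.

An element $\gamma$ of this centralizer preserves the image of $u-1$, on which the form is positive definite at every embedding. Let $\lambda$ be an eigenvalue of $\gamma$ on this subspace. Then $(\lambda-1)/3$ is an algebraic integer, and all its conjugates have modulus at most $2/3$. So $\lambda=1$, and $\gamma$ acts trivially on the image of $u-1$. At the chosen embeddings, this image gives the parallel normal fields of $\Fix(u)$, and (c) follows.

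Finally, let $z\in\Fix(u)$ and $\gamma z\in\Fix(u')$ with $u,u'\in S_j$ and $\gamma\in\Gamma_1$. The elements $\gamma u\gamma^{-1}$ and $u'$ of $s\Gamma_1$ have a common fixed point, so they are equal. By \eqref{cong}, $\gamma$ commutes with $s$ modulo $3^j$. Thus $\gamma\in\Gamma_j$, which is (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{simply}]
Regard $\cone=\CC^8/\Z_{11}$ as a cone of type $(2,2,4,4,4)$. By Theorem \ref{solitons}, Theorem \ref{main} applies to it and gives constants $p_0$ and $\mu$. Every large $n$ can be written as
\begin{align*}
n=2N'+3N'',\qquad N',N''\geq p_0+4,\qquad N'\text{ even}.
\end{align*}
Apply Lemma \ref{lattices} with $k=11$ and with $(\ell,t,N)=(2,1,N')$ and $(3,2,N'')$. We obtain lattices $\Gamma_j',\Gamma_j''$ and closed manifolds $P_j',P_j''$ with fixed sets $\Sigma_j',\Sigma_j''$. Let
\begin{align*}
O_j=(P_j'\times P_j'')/\Z_{11}
\end{align*}
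be the quotient by the diagonal action. As $11$ is prime, the action is free outside $\Sigma_j'\times\Sigma_j''$. So $O_j$ is an $X$-space for $X=(\HH^{N'})^2\times(\HH^{N''})^3$, with normal cone $\cone$ and width tending to infinity.

The singular set has bounded volume by Lemma \ref{lattices}(d). The volume of unit balls is bounded below because $P'_j\times P_j''$ covers $P_1'\times P_1''$. For large $j$, Theorem \ref{main} gives an Einstein metric on the resolution $\hat O_j$.

We claim that $\pi_1(\hat O_j)$ is finite. Both $\mathcal O(-11)$ and the cone with its vertex are simply connected, so $\pi_1(\hat O_j)=\pi_1(O_j)$ by van Kampen's theorem. Let $s$ denote the diagonal element. By \cite{Arm68}, $\pi_1(O_j)$ is the quotient of $(\Gamma_j'\times\Gamma_j'')\rtimes\langle s\rangle$ by the normal subgroup $T$ generated by the elements with a fixed point.

The group $T$ contains the commutators $[\gamma,s]\in\Gamma'_j$ for all $\gamma\in\Gamma_j'$. They are not all trivial, because a lattice has trivial centralizer in $\mathrm{SO}_0(N',1)^2$. The normal subgroup theorem \cite[Chapter IV]{Mar91} states that a noncentral normal subgroup of an irreducible lattice in a connected semisimple Lie group of real rank at least two, with finite center and no compact factors, has finite index. Hence $T\cap\Gamma_j'$ has finite index in $\Gamma_j'$. The same argument applies to $\Gamma_j''$, and the claim follows.

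Let $(M_j,g_j)$ be the universal cover of $\hat O_j$. It is closed. Its volume tends to infinity, because the widths do and unit balls have volume bounded below. Assertions (i) and (iii) and the bounded geometry follow from Theorem \ref{main}.

Since $N'$ is even, the Euler characteristic $\chi(P_j')$ is a fixed positive multiple of the volume and tends to infinity. By Lemma \ref{lattices}(d), $\chi(\Sigma_j')$ is bounded. Therefore
\begin{align*}
\chi(P_j'/\Z_{11})=\tfrac1{11}\big(\chi(P_j')+10\chi(\Sigma_j')\big)\to\infty.
\end{align*}
The space $H^*(P_j'/\Z_{11};\Q)=H^*(P_j';\Q)^{\Z_{11}}$ embeds into $H^*(O_j;\Q)$. The natural map $M_j\to O_j$ has nonzero degree, and $O_j$ satisfies rational Poincar\'e duality. So $H^*(O_j;\Q)$ embeds into $H^*(M_j;\Q)$, which completes the proof of (ii).

Finally, the first Chern class of the total space of $\mathcal O(-11)\to\CP^7$ takes the value $8-11=-3$ on a line in the zero section. Such a sphere, taken in a slice, lifts to $M_j$, and $w_2(M_j)$ does not vanish on it. By \cite{GL80}, every closed simply connected non-spin manifold of dimension at least five admits a metric of positive scalar curvature. This proves (iv).
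\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
For (ii), apply Lemma \ref{lattices} with $\ell=1$ and $t=m$. Theorems \ref{main} and \ref{solitons} then apply to the quotients of $\Gamma_j\backslash\HH^n$ by $\langle s\rangle$.

For (i), we use that hyperplane stabilizers in standard arithmetic lattices are separable \cite{Ber00}, see also \cite[Sections 2 and 3]{HJ24}. In every dimension there is therefore a closed hyperbolic manifold with finite covers which contain a fixed closed two-sided totally geodesic hypersurface with arbitrarily wide collar. Cutting along it and taking a component, we obtain manifolds $W_i$ with boundaries of bounded volume, arbitrarily wide boundary collars and a lower bound on the volume of unit balls.

With the product metric on each piece, $D_k(W_1,W_2)$ is then an $X$-space with singular set $\partial W_1\times\partial W_2$. It satisfies \eqref{hyp} with a fixed $\Lambda$ and has arbitrarily large width. Its normal cone consists of $2k$ quadrants, so it has angle $k\pi$ and type $(1,1)$. The resolution by $B=\R^2$ is the manifold $D_k(W_1,W_2)$ itself, and the assertion follows from Theorems \ref{main} and \ref{solitons}.
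\end{proof}

\end{document}
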